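\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{a4wide}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\G}{\mathbb G}
\newcommand{\Prob}{\mathcal P}
\newcommand{\F}{\mathcal F}
\newcommand{\Mk}{\mathsf M}
\newcommand{\EMD}{\mathrm{EMD}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\e}{\varepsilon}
\newcommand{\nr}[1]{\left\Vert#1\right\Vert}

\begin{document}

\title{Sketching planar Wasserstein distances requires more than polylogarithmic size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
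A sketch of a probability measure is a short random summary from which its distances to other measures can be estimated. We prove that on the $n\times n$ grid, and for every $p\geq1$, no sketch of polylogarithmic size determines the Wasserstein distance $W_p$ up to a constant factor. A constant factor requires at least $(\log n)^{c\log\log\log n}$ bits, and a polylogarithmic size forces the loss of a power of $\log n$. For $p=1$, this gives a negative answer to two questions of Indyk on the earth mover distance, one about sketches and one about data streams. The bound applies to arbitrary non-linear sketches, and already to measures that are close to uniform.
\end{abstract}

\section{Introduction}

A major reason for embedding Wasserstein spaces into linear spaces is computational. Each measure is processed once, on its own, and measures are then compared through their images. When the target is a Hilbert space, a random projection shrinks these images to a few numbers. Letrouit and M\'erigot \cite{LM} recently showed that the linearized optimal transport, sliced-Wasserstein and kernel mean embeddings are bi-H\"older under moment bounds. Such estimates, however, do not recover the distance up to a constant factor, and known obstructions \cite{NS,ANN} show that this is not a defect of these particular maps. It is therefore natural to give up the linear structure, and to ask whether \emph{any} short summary determines the Wasserstein distance up to a constant factor.

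The question is formalized as follows. Let $(\mathcal X,d)$ be a metric space, $D\geq1$ and $\tau>0$. A \emph{protocol with $s$ bits} for the threshold $\tau$ is a random pair of maps $M:\mathcal X\to\{0,1\}^s$ and $F:\{0,1\}^s\times\mathcal X\to\{0,1\}$ such that, for all $x,x'\in\mathcal X$,
\begin{equation}\label{e:protocol}
\begin{aligned}
d(x,x')\leq\tau\ &\Longrightarrow\ \PP\big(F(M(x),x')=0\big)\geq 2/3,\\
d(x,x')>D\tau\ &\Longrightarrow\ \PP\big(F(M(x),x')=1\big)\geq 2/3.
\end{aligned}
\end{equation}
We denote by $s_D(\mathcal X,d)$ the least $s$ for which a protocol exists for every $\tau$. A \emph{sketch} is the special case in which $F$ sees $x'$ only through $M(x')$, so lower bounds on $s_D$ apply to sketches. Hilbert spaces and $L^1$ have sketches of constant size with $D=2$ \cite{KOR}. Through quantile functions, so do $W_1$ and $W_2$ on the real line.

The first non-trivial case is that of images, that is, of the set $\Prob([n]^2)$ of probability measures on the grid $[n]^2=\{1,\dots,n\}^2$. Most of the literature concerns $W_1$ and its version for point sets, the earth mover distance
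$$
\EMD(A,A')=\min_{\pi:A\to A'\text{ bijective}}\ \sum_{x\in A}|x-\pi(x)|,\qquad A,A'\subset[n]^2,\quad |A|=|A'|.
$$
This distance embeds into $L^1$ with distortion $O(\log n)$ \cite{Charikar,IT}, which gives very short sketches with $D=O(\log n)$. A constant factor can be reached at a polynomial price.

\begin{theorem}[Andoni, Do Ba, Indyk, Woodruff \cite{ADIW}]\label{t:adiw}
For every $\e\in(0,1)$, the earth mover distance on $[n]^2$ has sketches of size $n^\e(\log n)^{O(1)}$ with $D=O(1/\e)$.
\end{theorem}

Indyk asked whether a constant factor can be achieved with polylogarithmic size, first for data streams and then for sketches \cite[Problems 7 and 49]{Open}. Naor and Schechtman \cite{NS} showed that this cannot be done through an embedding into $L^1$, and Gartland and Ostrovskii \cite{GO} proved that the distortion $\log n$ is optimal. These results do not settle the matter: the Ulam metric does not embed into $L^1$ either, yet it has polylogarithmic sketches with constant $D$ \cite{AIK}. For general sketches, the main lower bound known to us is the following.

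\begin{theorem}[Andoni, Krauthgamer, Razenshteyn \cite{AKR}]
The earth mover distance on $[n]^2$ has no sketches for which both $s$ and $D$ are bounded independently of $n$.
\end{theorem}

Its proof converts a sketch into an embedding whose distortion is of order $sD$. Since an embedding into $L^1$ with distortion $O(\log n)$ exists, this route stops at $s\approx\log n$. We go past this barrier and answer both questions in the negative.

\begin{theorem}[Informal]
Let $p\geq1$. A summary of measures on $[n]^2$ that determines $W_p$ up to a constant factor cannot have polylogarithmic size. A summary of polylogarithmic size determines $W_p$ only up to a power of $\log n$.
\end{theorem}

We now give the precise statements, and then outline the proof. Throughout, $c$, $C$ and $\gamma_0$ are positive universal constants, and $c$ and $C$ may change from line to line.

\subsection{Sketches of Wasserstein distances}

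\begin{theorem}\label{t:Wp}
Let $p\geq1$ and $D\geq2$, and assume that $\gamma=\dfrac{\log\log n}{p\log D}\geq\gamma_0$. Then
$$
s_D\big(\Prob([n]^2),W_p\big)\geq(\log n)^{c\log\gamma}.
$$
The same bound holds on the subset of measures that give to every point a mass between $\frac3{4n^2}$ and $\frac5{4n^2}$.
\end{theorem}

For fixed $p$ and $D$, the right-hand side is at least $(\log n)^{c\log\log\log n}$ for large $n$. Conversely, if the size is at most $(\log n)^K$, then $\gamma$ is bounded in terms of $K$, and therefore $D\geq(\log n)^{c(K)/p}$. For $p=1$, the classical factor $O(\log n)$ is thus optimal among polylogarithmic sketches, up to the value of the exponent.

A large gap remains between Theorem \ref{t:Wp} and Theorem \ref{t:adiw}, and we do not determine the optimal size. Our proof also does not cover protocols with several rounds of interaction.

\subsection{Point sets and data streams}
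Indyk's questions were asked for point sets. In this setting, \eqref{e:protocol} is required only for pairs of sets with the same cardinality.

\begin{theorem}\label{t:emd}
Let $D\geq2$, and assume that $\gamma=\log\log n/\log D\geq\gamma_0$. Then every protocol for the earth mover distance on $[n]^2$ with factor $D$ needs $(\log n)^{c\log\gamma}$ bits, for some threshold $\tau$.
\end{theorem}

In the streaming problem, an algorithm reads red and blue points of $[n]^2$ in a single pass, and must estimate the earth mover distance between the two colour classes. If the red points come first, the memory of the algorithm after the last red point is a message $M(A)$. This gives the following consequence.

\begin{corollary}
Under the assumptions of Theorem \ref{t:emd}, a randomized one-pass algorithm that approximates the earth mover distance within a factor $D$, with probability $2/3$, uses at least $(\log n)^{c\log\gamma}$ bits of memory. This holds even if points are never deleted.
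\end{corollary}

\subsection{Families of Hilbertian embeddings}
A natural way around the distortion of a single embedding is to use several of them, for instance linearizations at several reference measures, and to keep the largest or the smallest distance. Polylogarithmically many embeddings do not suffice, however they are chosen.

\begin{corollary}\label{c:hilbert}
Let $\Phi_1,\dots,\Phi_J$ be maps from $\Prob([n]^2)$ to Hilbert spaces. Let $\delta(\mu,\nu)$ be either $\max_j\nr{\Phi_j(\mu)-\Phi_j(\nu)}$ or $\min_j\nr{\Phi_j(\mu)-\Phi_j(\nu)}$. If $W_p\leq\delta\leq DW_p$, with $p,D,\gamma$ as in Theorem \ref{t:Wp}, then $J\geq(\log n)^{c\log\gamma}$.
\end{corollary}

\subsection{Outline of the proof}
We construct two random signed measures, one with a small transport norm and one with a large transport norm. Both come from a flow that splits repeatedly along a tree of parallel horizontal lines. At certain \emph{marked} vertices, the flow also concentrates on half of its support, and only these vertices contribute to the signed measure. The contributions along one branch telescope, whereas those of different branches add up. The norm is therefore comparable to the fraction of branches that carry a mark (Lemma \ref{l:norm}).

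The rest of the proof shows that a short message cannot detect this fraction. First, there are two random markings for which the fractions are very different, but which agree on every configuration of vertices with few nested levels (Lemma \ref{l:marking}). Second, the flow splits according to heavy-tailed weights spread over $m$ dyadic scales, where $m$ is a power of $\log n$. We show that each additional nested level then costs a Fourier character a power of $m$ (Lemma \ref{l:approx}). Third, an entropy argument reduces an arbitrary message to a superposition of characters of small average size (Proposition \ref{p:indist}).

Several ingredients have earlier relatives. The alternation of splittings in series and in parallel is that of diamond and Laakso graphs, whose transportation cost spaces are studied in \cite{DKO,BGS,GO}. Lemma \ref{l:marking} is in the spirit of the locally indistinguishable graphs of Kuhn, Moscibroda and Wattenhofer \cite{KMW}. The weights are suggested by the logarithmic overhead of precision sampling \cite{AKO}. The Fourier analysis of a message about a uniformly random input is a standard tool in one-way communication \cite{GKKRW}, and the replacement of amplitudes by functions of low complexity recalls the polynomial method \cite{BBCMW}. The passage from $p=1$ to $p>1$ relays mass through a background measure, as in \cite{ANN}.

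\subsection*{AI disclosure} This article, including its proofs, was produced by an AI system. It has not been refereed.

\section{Proofs for the construction of the hard instances}\label{s:construction}

In Sections \ref{s:construction} and \ref{s:indist}, we fix integers $k\geq1$, $L\geq2$ and $m$, and we set
\begin{equation}\label{e:param}
r=2k+3,\qquad h=L^{2^r-1},\qquad B=2^m.
\end{equation}
We assume that $m$ is larger than a universal constant and that $h\leq m^{1/4}$. In particular $L\leq m^{1/4}$ and $k\leq\log m$.

Let $\T$ be the complete $B$-ary tree with $h$ levels. The level of a vertex $v$ is denoted by $|v|$, and the root $o$ has level $1$. A \emph{branch} is a path from the root to a leaf. The \emph{subtree} of $v$ consists of $v$ and its descendants, and sums or products over $c$ run over the children of the vertex under consideration. We write $v\wedge v'$ for the lowest common ancestor. A set $S\subset\T$ is \emph{closed} if it is stable under $\wedge$. Its \emph{height} is the largest number of its elements that lie on one branch.

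\subsection{Two random markings}

\begin{lemma}\label{l:marking}
There are two laws $\PP_0,\PP_1$ for a random set $\Mk\subset\T$ of marked vertices such that:
\begin{enumerate}
\item[(i)] under $\PP_0$, each branch meets $\Mk$ with probability at most $r/L$;
\item[(ii)] under $\PP_1$, every branch meets $\Mk$;
\item[(iii)] if $S$ is closed and has height at most $r$, then $\Mk\cap S$ has the same law under $\PP_0$ and $\PP_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L_i=L^{2^{r-i}}$ and $h_i=L_1\cdots L_i$, so that $h_0=1$ and $h_r=h$. We define by induction two laws $\PP^i_0,\PP^i_1$ on markings of the $B$-ary tree with $h_i$ levels. For $i=0$, the single vertex is unmarked under $\PP_0^0$ and marked under $\PP_1^0$.

For $i\geq1$, cut the tree into $L_i$ layers of $h_{i-1}$ consecutive levels. Each layer is a disjoint union of trees with $h_{i-1}$ levels, which we call cells. Given a word $\omega\in\{0,1\}^{L_i}$, mark the cells independently, using the law $\PP^{i-1}_{\omega_t}$ for the cells of layer $t$. The word is itself random:
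\begin{itemize}
\item under $\PP^i_0$, it is $(1,\dots,1)$ with probability $1/L_i$, and $(0,\dots,0)$ otherwise;
\item under $\PP^i_1$, it has exactly one letter $1$, at a uniformly random position.
\end{itemize}
We take $\PP_0=\PP_0^r$ and $\PP_1=\PP_1^r$. Property (ii) follows by induction. The probability $p_i$ that a given branch is marked under $\PP^i_0$ satisfies $p_0=0$ and $p_i\leq1/L_i+L_ip_{i-1}$. Since $L_{i-1}=L_i^2$, we get $p_i\leq i/L_i$, which gives (i).

For (iii), we show that $\PP_0^i$ and $\PP_1^i$ agree on closed sets of height at most $i$. This is trivial for $i=0$. Let $i\geq1$, let $S\neq\emptyset$ be such a set, and let $v\in S$ be the common ancestor of all its elements. The intersection of $S$ with a cell is closed. If the cell does not contain $v$, this intersection has height at most $i-1$, so by induction its marking has the same law for both letters. Hence the law of $\Mk\cap S$ given $\omega$ depends only on the letter of the layer containing $v$. This letter equals $1$ with probability $1/L_i$ under both laws.
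\end{proof}

\subsection{From markings to signed measures}
Independently of $\Mk$, we attach to the vertices independent random variables: uniform signs $\e_v,\e'_v\in\{\pm1\}$, and weights $u_v$ such that
\begin{equation}\label{e:weights}
\PP\Big(u_v=\frac{2^t}{mB}\Big)=2^{-t}\quad(1\leq t\leq m),\qquad\PP(u_v=0)=2^{-m}.
\end{equation}
Note that $B\,\E u_v=1$ and $B\,\E u_v^2\leq2/m^2$. Each vertex receives a \emph{label} $z_v$, a \emph{mass} $w_v$ and an \emph{address} $\sigma_v\in\{\pm1\}^{|v|-1}$, as follows. We set $z_v=\e_v$ if $v\in\Mk$, and $z_v=0$ otherwise. The root has mass $1$ and empty address. For a child $c$ of $v$,
$$
w_c=w_vu_c,\qquad\sigma_c=\begin{cases}(\sigma_v,\e_v)&\text{if }v\in\Mk,\\(\sigma_v,\e'_c)&\text{if }v\notin\Mk.\end{cases}
$$
In particular $\E w_v=B^{1-|v|}$.

We now place the tree in the unit square. Let $q=8B^2$, $\ell_j=q^{-j}$ and $N=q^h$, and let $\Omega=\{0,1/N,\dots,1\}^2$. For $1\leq j\leq h$, let $\rho_j:[0,1)\to\{\pm1\}$ be equal to $(-1)^i$ on $[i\ell_j,(i+1)\ell_j)$. Since $q$ is even, the $\rho_j$ are independent uniform signs under the Lebesgue measure. For $\sigma\in\{\pm1\}^{j-1}$, the product
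$$
R_\sigma=\prod_{i<j}(1+\sigma_i\rho_i)
$$
is non-negative, has integral $1$, and is constant on the intervals of length $\ell_{j-1}$ of the subdivision.

The vertex $v$ corresponds to a horizontal line with ordinate $y_v$. We take $y_o=0$, and the children of a vertex $v$ of level $j$ have ordinates $y_v+4i\ell_{j+1}$, $1\leq i\leq B$. The open interval $I_v=(y_v-2\ell_j,y_v+2\ell_j)$ contains the intervals of the children of $v$, and the intervals of two siblings are disjoint. All descendants of $v$ have their ordinate within $\ell_j$ of $y_v$.

For a signed measure $\eta$ with finite support and total mass zero, let $|\eta|_1$ be its total variation, and let
$$
\nr\eta=\sup\Big\{\int f\dd\eta\ \Big|\ \mathrm{Lip}(f)\leq1\Big\}
$$
be the cost of transporting $\eta_+$ onto $\eta_-$. If $\eta$ is supported on $\Omega$, then
\begin{equation}\label{e:l1}
|\eta|_1\leq2N\nr\eta.
\end{equation}
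For a step function $U$ on $[0,1)$ and $y\in\R$, define the signed measure $\partial(U,y)$ by
$$
\int f\dd\,\partial(U,y)=\int_0^1U(x)\,\partial_xf(x,y)\dd x.
$$
Its atoms are located at the jumps of $U$ (extended by zero), with masses opposite to these jumps. If $U$ is constant on the intervals of length $\ell_j$, then
\begin{equation}\label{e:dipole}
\nr{\partial(U,y)}\leq\nr U_{L^1},\qquad\nr{\partial(U,y)-\partial(U,y')}\leq\frac{2|y-y'|}{\ell_j}\nr U_{L^1}.
\end{equation}
For $v\in\T$ and $\sigma\in\{\pm1\}^{|v|-1}$, we set $d_{v,\sigma}=\partial(\rho_{|v|}R_\sigma,y_v)$. This measure is supported on $\Omega$, has integer masses, and satisfies $\nr{d_{v,\sigma}}\leq1$. Our random signed measure is
$$
Y=\sum_{v\in\T}w_vz_v\,d_{v,\sigma_v}.
$$

\begin{lemma}\label{l:norm}
Fix the marking $\Mk$, and let $\pi$ be the fraction of branches that meet it. Then $\E\nr Y\leq3\pi$. If $\pi=1$, then $\PP(\nr Y\geq0.6)\geq1-15h/m$.
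\end{lemma}

\begin{proof}
Let $\Mk^*$ be the set of marked vertices with no marked strict ancestor. Their subtrees are disjoint and contain $\Mk$, and $\sum_{v\in\Mk^*}B^{1-|v|}=\pi$.

\emph{Upper bound.} Set $\beta_v=\partial(R_{\sigma_v},y_v)$ and $\beta_v^+=\partial((1+z_v\rho_{|v|})R_{\sigma_v},y_v)$. Both have norm at most $1$, and $z_vd_{v,\sigma_v}=\beta_v^+-\beta_v$. Let $v$ be a vertex of level $j<h$, and let $e_c$ be the last letter of the address of its child $c$. By \eqref{e:dipole}, moving $\beta_c$ to the line of $v$ costs at most $8B\ell_{j+1}/\ell_j=1/B$. Since $R_{\sigma_c}=(1+e_c\rho_j)R_{\sigma_v}$, we obtain
$$
\Big\Vert\beta_v^+-\sum_cu_c\beta_c\Big\Vert\leq\frac1B\sum_cu_c+\Big|1-\sum_cu_c\Big|+\Big|z_v-\sum_cu_ce_c\Big|.
$$
Whether or not $v$ is marked, each of the last two terms has second moment at most $2/m^2$. The right-hand side is therefore independent of $w_v$ and has mean at most $4/m$.

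Now let $v\in\Mk^*$. The contribution of its subtree to $Y$ telescopes into
$$
-w_v\beta_v+\sum_{v'\text{ leaf}}w_{v'}\beta^+_{v'}+\sum_{v'\text{ not a leaf}}w_{v'}\Big(\beta_{v'}^+-\sum_cu_c\beta_c\Big),
$$
where $v'$ ranges over the subtree. Each level of the subtree has expected total mass $B^{1-|v|}$. The expected norm of this contribution is thus at most $(2+4h/m)B^{1-|v|}$. Summing over $\Mk^*$ gives the first claim.

\emph{Lower bound.} Let $\zeta(t)=\min(1,(2-|t|)_+)$, and define on $[0,1]\times\R$
$$
f(x,y)=\sum_{v\in\Mk^*}z_v\,\zeta\Big(\frac{y-y_v}{\ell_{|v|}}\Big)\int_0^x\rho_{|v|}\mathbf 1_{\{R_{\sigma_v}>0\}}.
$$
The integral is bounded by $\ell_{|v|}$, and the terms vanish outside the disjoint strips $[0,1]\times I_v$. Hence $f$ is $\sqrt2$-Lipschitz. If $v'$ is in the subtree of $v\in\Mk^*$, then
$$
\int f\dd d_{v',\sigma_{v'}}=z_v\int_0^1\rho_{|v'|}R_{\sigma_{v'}}\,\rho_{|v|}\mathbf 1_{\{R_{\sigma_v}>0\}}.
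$$
This equals $z_v$ if $v'=v$. Otherwise it vanishes, because $\rho_{|v'|}$ is independent of the other factors. Consequently $\sqrt2\nr Y\geq\sum_{v\in\Mk^*}w_v$.

If $\pi=1$, then $\sum_{v\in\Mk^*}w_v-1$ is the sum of $w_{v'}(\sum_cu_c-1)$ over the strict ancestors $v'$ of elements of $\Mk^*$. Its absolute value has mean at most $\sqrt2h/m$. By Markov's inequality, $\sum_{v\in\Mk^*}w_v\geq0.9$ with probability at least $1-15h/m$, and the second claim follows.
\end{proof}

\section{Proofs for the indistinguishability of the hard instances}\label{s:indist}

From now on, $\PP_0,\PP_1$ and $\E_0,\E_1$ refer to the joint law of the marking and of all the other variables.

\subsection{Functions of small height}
Let $v\in\T$ and $l\geq1$. We denote by $\mathcal E_l(v)$ the linear span of the complex functions of
\begin{equation}\label{e:family}
\Big((u_{v'})_{v'\in\T},\ (z_{v'},\sigma_{v'})_{v'\in S}\Big),
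\end{equation}
where $S$ ranges over the non-empty closed subsets of the subtree of $v$ that have height at most $l$. We also set $\mathcal E_0(v)=\{0\}$. For $l\geq1$, the following properties are immediate.
\begin{enumerate}
\item[(a)] The space $\mathcal E_l(v)$ contains $\mathcal E_l(c)$ for each child $c$ of $v$.
\item[(b)] It is stable under multiplication by functions of $(w_v,\sigma_v)$, since $\sigma_v$ is a prefix of every address in the subtree.
\item[(c)] It contains $g\prod_c(1+f_c)$ whenever $g$ is a function of $(w_v,z_v,\sigma_v)$ and $f_c\in\mathcal E_{l-1}(c)$. Indeed, one expands the product and adds $v$ to the union of the closed sets involved.
\end{enumerate}

\begin{lemma}\label{l:gram}
If $G,G'\in\mathcal E_{k+1}(o)$, then $\E_0\,G\overline{G'}=\E_1\,G\overline{G'}$.
\end{lemma}

\begin{proof}
Let $S,S'$ be closed, of height at most $k+1$. The smallest closed set containing them is obtained by adding the vertices $v\wedge v'$, with $v\in S$ and $v'\in S'$. We claim that a branch contains at most one new vertex. Suppose that $x=v\wedge v'$ is new, and that another new vertex lies in the subtree of a child $c$ of $x$. This subtree then meets both $S$ and $S'$. One of $v,v'$ lies outside it, say $v$. For $v''\in S$ in the subtree of $c$, we get $x=v\wedge v''\in S$, a contradiction. Thus $G\overline{G'}\in\mathcal E_r(o)$, since $r=2(k+1)+1$.

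By Lemma \ref{l:marking}(iii), it remains to check that for a closed set $S$, the law of the family \eqref{e:family} given $\Mk$ depends only on $\Mk\cap S$. Let $v\notin S$. As $S$ is closed, at most one child $c$ of $v$ has a subtree that meets $S$. If there is none, marking $v$ has no effect on the family. If there is one, marking $v$ only replaces $\e'_c$ by $\e_v$ as the last letter of $\sigma_c$. Neither sign appears anywhere else in the family, so its law is unchanged.
\end{proof}

\subsection{Approximation of characters}
A \emph{frequency} is a family of real numbers $\xi(v,\sigma)$, indexed by $v\in\T$ and $\sigma\in\{\pm1\}^{|v|-1}$. We associate with it the size and the random phase
$$
[\xi]=\sum_{v,\sigma}(2B)^{1-|v|}|\xi(v,\sigma)|,\qquad G_\xi=\exp\Big(\ii\sum_{v\in\T}w_vz_v\,\xi(v,\sigma_v)\Big).
$$
The next lemma is the heart of the proof, and is the reason for the choice \eqref{e:weights}.

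\begin{lemma}\label{l:approx}
For every frequency $\xi$, there is $\widetilde G_\xi\in\mathcal E_{k+1}(o)$ such that, for every fixed marking,
$$
\E\,|\widetilde G_\xi-G_\xi|^2\leq32\,m^{-k/2}\,[\xi].
$$
\end{lemma}

\begin{proof}
\emph{Step 1: notation.} Set
$$
g_v=e^{\ii w_vz_v\xi(v,\sigma_v)},\qquad G_v=g_v\prod_cG_c,
$$
so that $G_o=G_\xi$. Define, starting from the leaves,
$$
\lambda(v,\sigma)=|\xi(v,\sigma)|+\frac1{2B}\sum_c\sum_{e=\pm1}\lambda(c,(\sigma,e)),
$$
and let $n_v=w_v\lambda(v,\sigma_v)$ be the \emph{load} of $v$. Thus $n_o=[\xi]$.

Fix the marking. Let $\F_v$ be generated by the variables $u,\e'$ at $v$ and the variables $u,\e,\e'$ at its strict ancestors. Let $\F_v^+$ be obtained by adding $\e_v$. The load $n_v$ is $\F_v$-measurable. Given $\F_v^+$, the variables attached to the subtrees of the different children of $v$ are independent. Given $\F_v$, the last letter of each $\sigma_c$ is uniform. Therefore $\bar n_v=\sum_c\E[n_c|\F_v^+]$ satisfies
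\begin{equation}\label{e:load}
w_v|\xi(v,\sigma_v)|+\E[\bar n_v|\F_v]=n_v,\qquad w_v|\xi(v,\sigma_v)|+\bar n_v\leq2n_v.
\end{equation}
Since $|G_v-1|\leq|g_v-1|+\sum_c|G_c-1|$, an induction from the leaves gives
\begin{equation}\label{e:first}
\E\big[|G_v-1|\,\big|\,\F_v\big]\leq n_v.
\end{equation}
We measure errors with $\phi(t)=(1+t)^2-1$. For independent non-negative variables $\Delta_c$,
\begin{equation}\label{e:product}
\E\,\phi\Big(\prod_c(1+\Delta_c)-1\Big)\leq\exp\Big(\sum_c\E\,\phi(\Delta_c)\Big)-1.
\end{equation}

\emph{Step 2: the approximations.} Let $\eta_l=4m^{-l/2}$, and for $l\geq1$ let $\Lambda_l=1/(2\eta_{l-1})$, which is larger than $m^{-l}$. Set $G_v^0=1$, and for $1\leq l\leq k$,
$$
G_v^l=\begin{cases}
g_v+\sum_c(G_c^l-1)&\text{if }n_v\leq m^{-l},\\[2pt]
g_v\prod_cG_c^{l-1}&\text{if }m^{-l}<n_v\leq\Lambda_l,\\[2pt]
1&\text{if }n_v>\Lambda_l.
\end{cases}
$$
These formulas do not refer to the marking, and (a), (b), (c) show that $G_v^l-1\in\mathcal E_l(v)$. We claim that for $0\leq l\leq k$ and for every child $c$ of any vertex $v$,
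\begin{equation}\label{e:claim}
\E\big[\phi(|G_c^l-G_c|)\,\big|\,\F_v^+\big]\leq\eta_{l,|c|}\,\E[n_c|\F_v^+],
\end{equation}
where $\eta_{0,j}=\eta_0$, and $\eta_{l,j}=\frac{h+1-j}h\eta_l$ for $l\geq1$. For $l=0$, this follows from \eqref{e:first}, because $\phi(t)\leq4t$ on $[0,2]$. We proceed by induction on $l$, and for fixed $l\geq1$ by induction from the leaves.

\emph{Step 3: the error for a given load.} Let $v$ have level $j\geq2$, and assume \eqref{e:claim} for its children at the orders $l-1$ and $l$. We show that $E_v=\E[\phi(|G_v^l-G_v|)|\F_v]$ satisfies
\begin{equation}\label{e:cases}
E_v\leq\begin{cases}
\eta_{l,j+1}n_v+Cn_v^{3/2}&\text{if }n_v\leq m^{-l},\\
4\eta_{l-1}n_v&\text{if }m^{-l}<n_v\leq\Lambda_l,\\
8&\text{if }n_v>\Lambda_l.
\end{cases}
\end{equation}
The third case is clear. In the second case, since $|G_c|=1$, we have
$$
|G_v^l-G_v|\leq\prod_c\big(1+|G_c^{l-1}-G_c|\big)-1.
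$$
By \eqref{e:product} given $\F_v^+$, \eqref{e:claim} and \eqref{e:load}, we get $E_v\leq e^{2\eta_{l-1}n_v}-1\leq4\eta_{l-1}n_v$.

In the first case, $|G_v^l-G_v|\leq V+V'$, where
$$
V=\sum_c|G_c^l-G_c|,\qquad V'=\Big|g_v+\sum_c(G_c-1)-g_v\prod_cG_c\Big|.
$$
By \eqref{e:product} and \eqref{e:claim}, we have $\E[\phi(V)|\F_v^+]\leq\exp(\eta_{l,j+1}\bar n_v)-1$. Both parts of \eqref{e:load} then give
$$
\E[\phi(V)|\F_v]\leq\eta_{l,j+1}n_v+Cn_v^2.
$$
To bound $V'$, denote by $x_0,\dots,x_B$ the numbers $|g_v-1|$ and $|G_c-1|$. Since $g_v$ and the $G_c$ have modulus one, $V'\leq\sum_{i<i'}x_ix_{i'}$. Given $\F_v^+$, the $x_i$ are independent and lie in $[0,2]$. Their means sum to at most $2n_v\leq1$, by \eqref{e:load} and \eqref{e:first}. Every term of $\sum_{i<i'}x_ix_{i'}$ and of its square involves at least two distinct indices. Using $x_i^2\leq2x_i$, we obtain $\E[\phi(V')|\F_v]\leq Cn_v^2$. Finally, $\phi(V+V')=\phi(V)+\phi(V')+2VV'$, and $\E[VV'|\F_v]\leq Cn_v^{3/2}$ by the Cauchy--Schwarz inequality. This proves \eqref{e:cases}.

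\emph{Step 4: averaging over the scales.} Condition on $\F^+_{v'}$, where $v'$ is the parent of $v$, and on $\e'_v$. By \eqref{e:weights}, there is then a number $\alpha\geq0$ such that $n_v=\alpha2^t$ with probability $2^{-t}$ for $1\leq t\leq m$, and $n_v=0$ otherwise. The mean of $n_v$ is $m\alpha$, and $E_v=0$ when $n_v=0$. If $\alpha>0$, the ratio between the means of $E_v$ and of $n_v$ is therefore the average of $E_v/n_v$ over the $m$ values of $t$. At most $Cl\log m$ of these values fall in the second case of \eqref{e:cases}. In the other two cases, the terms $Cn_v^{1/2}$ and $8/n_v$ form geometric series. Hence the ratio is at most
$$
\eta_{l,j+1}+\frac Cm\Big(m^{-l/2}+\eta_{l-1}\,l\log m+\frac1{\Lambda_l}\Big)\leq\eta_{l,j+1}+\frac{C\,l\log m}{\sqrt m}\,\eta_l\leq\eta_{l,j},
$$
where we used $l\leq\log m$ and $h\leq m^{1/4}$. Averaging over $\e'_v$ gives \eqref{e:claim} for $v$, and completes the induction.

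\emph{Step 5: the root.} If $2\eta_k[\xi]\leq1$, we take $\widetilde G_\xi=g_o\prod_cG_c^k$, which belongs to $\mathcal E_{k+1}(o)$ by (c). As in the second case of Step 3, the mean squared error is at most $4\eta_k[\xi]$. Otherwise we take $\widetilde G_\xi=1$, and the squared error is at most $4\leq8\eta_k[\xi]$.
\end{proof}

\subsection{From messages to characters}
Let $\Theta=(mB)^h$, so that all the numbers $\Theta w_v$ are integers, and let $K=8h\Theta$. We add to $\Theta Y$ an independent noise. Let $(Z_t)_{t\geq0}$ be the continuous-time random walk on $\Z^\Omega$, started at $0$, that makes each of the jumps
$$
\pm\kappa\,d_{v,\sigma}\quad\text{at rate}\quad\frac{\Theta\,(2B)^{1-|v|}}{m^2\kappa^2},\qquad v\in\T,\quad\sigma\in\{\pm1\}^{|v|-1},\quad\kappa\in\{1,\dots,K\}.
$$
Since $\sum_{v,\sigma}(2B)^{1-|v|}=h$ and $\log K\leq Chm$, this noise is small:
\begin{equation}\label{e:noise}
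\E\nr{Z_1}\leq\frac{2\Theta h(1+\log K)}{m^2}\leq\frac{C\Theta}{\sqrt m}.
\end{equation}
We set $X=\Theta Y+Z_1$. This is an element of $\Z^\Omega$ with total mass zero.

\begin{proposition}\label{p:indist}
Let $Q\geq2$ be an integer, and let $a$ be uniform in $\G=(\Z/Q\Z)^\Omega$ and independent of $X$. Let $M:\G\to\{0,1\}^s$ and $F:\{0,1\}^s\times\G\to\{0,1\}$ be arbitrary maps. Then the probabilities $P_i=\PP_i(F(M(a),a+X)=1)$ satisfy
$$
|P_1-P_0|\leq23\,m^{-k/4}\sqrt{1+m^2s}.
$$
\end{proposition}

\begin{proof}
Let $p_t$ be the law of $(M(a),a+Z_t)$ on $\{0,1\}^s\times\G$. Let $\nu(y)$ be the total rate of the jump $y$, and define
$$
\mathcal D(p)=\sum_y\nu(y)\sum_{\theta\in\{0,1\}^s}\ \sum_{b\in\G}\Big(\sqrt{p(\theta,b+y)}-\sqrt{p(\theta,b)}\Big)^2.
$$
The entropy $H(t)$ of $p_t$ equals $\log|\G|$ at $t=0$, and never exceeds $\log|\G|+s\log2$. Since $\nu$ is symmetric and $(x-x')\log(x/x')\geq4(\sqrt x-\sqrt{x'})^2$, we have $H'(t)\geq2\mathcal D(p_t)$ for $t>0$. The functional $\mathcal D$ is convex and invariant under translations in $b$, so $\mathcal D(p_t)$ is non-increasing. Integrating over $[0,1]$ gives $\mathcal D(p_1)\leq s$.

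Consider the unit vector $\Psi=\sqrt{p_1}$ of $\ell^2(\{0,1\}^s\times\G)$. Its Fourier expansion in the variable $b$ is an orthogonal sum $\Psi=\sum_\chi\Psi_\chi$ over the characters $\chi$ of $\G$. Write $\overline{\chi(d_{v,\sigma})}=e^{\ii\vartheta(v,\sigma)}$ with $|\vartheta(v,\sigma)|\leq\pi$, and let $\xi_\chi=\Theta\vartheta$. Then $\overline{\chi(\Theta Y)}=G_{\xi_\chi}$. For $|\vartheta|\leq\pi$,
$$
4\sum_{\kappa=1}^K\frac{1-\cos\kappa\vartheta}{\kappa^2}\geq2\pi|\vartheta|-\vartheta^2-\frac8K\geq|\vartheta|-\frac8K.
$$
By the choice of $K$, this implies $\sum_y\nu(y)|\chi(y)-1|^2\geq m^{-2}([\xi_\chi]-1)$. Parseval's identity turns $\mathcal D(p_1)\leq s$ into
\begin{equation}\label{e:energy}
\sum_\chi\nr{\Psi_\chi}_2^2\,[\xi_\chi]\leq1+m^2s.
\end{equation}

Given $Y$, the law of $(M(a),a+X)$ is the square of
$$
\Psi^Y(\theta,b):=\Psi(\theta,b-\Theta Y)=\sum_\chi G_{\xi_\chi}\Psi_\chi(\theta,b).
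$$
Therefore $P_i=\E_i\Vert F\,\Psi^Y\Vert_2^2$, where $F$ acts by pointwise multiplication. Let $\widetilde\Psi=\sum_\chi\widetilde G_{\xi_\chi}\Psi_\chi$. By orthogonality, Lemma \ref{l:approx} and \eqref{e:energy},
$$
\E_i\Vert\widetilde\Psi-\Psi^Y\Vert_2^2\leq32\,m^{-k/2}(1+m^2s),\qquad i=0,1.
$$
On the other hand, Lemma \ref{l:gram} shows that
$$
\E_i\Vert F\,\widetilde\Psi\Vert_2^2=\sum_{\chi,\chi'}\E_i\Big[\widetilde G_{\xi_\chi}\overline{\widetilde G_{\xi_{\chi'}}}\Big]\langle F\Psi_\chi,F\Psi_{\chi'}\rangle
$$
does not depend on $i$. The triangle inequality now gives
$$
\big|\sqrt{P_1}-\sqrt{P_0}\big|\leq2\sqrt{32}\,m^{-k/4}\sqrt{1+m^2s},
$$
and we conclude with $|P_1-P_0|\leq2|\sqrt{P_1}-\sqrt{P_0}|$.
\end{proof}

\section{Proofs for Wasserstein distances, point sets and Hilbertian embeddings}

We first combine the two previous sections into a lower bound for integer-valued measures. All the statements of the introduction then follow by elementary reductions.

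\subsection{Integer-valued measures}

\begin{proposition}\label{p:integer}
Let $D'\geq2$, and assume that $\gamma'=\log\log n/\log D'$ is larger than a universal constant. There are integers $N,Q$ with $5QN\leq n$, and a threshold $\tau>0$, with the following property. Let $\Omega=\{0,1/N,\dots,1\}^2$. Any protocol that distinguishes $\nr{a-a'}\leq\tau$ from $\nr{a-a'}>D'\tau$, for all $a,a'\in\{0,\dots,Q-1\}^\Omega$ with the same total mass, uses at least $(\log n)^{c\log\gamma'}$ bits.
\end{proposition}

\begin{proof}
We choose
$$
k=\big\lfloor\tfrac14\log_2\gamma'\big\rfloor,\qquad L=\lceil1000\,rD'\rceil,\qquad m=\big\lfloor(\tfrac16\log_2n)^{4/5}\big\rfloor,
$$
with $r$ and $h$ given by \eqref{e:param}. Since $2^r\leq8\sqrt{\gamma'}$, we have
$$
\log h\leq C\sqrt{\gamma'}\,\log\gamma'\,\log D'=C\,\frac{\log\gamma'}{\sqrt{\gamma'}}\log\log n.
$$
Thus $h\leq m^{1/4}$ when $\gamma'$ is large, and Sections \ref{s:construction} and \ref{s:indist} apply. Let $Q=800N\Theta$ and $\tau=400\,\Theta r/L$. Then $5QN=4000\,q^{2h}(mB)^h\leq2^{6mh}\leq n$, and $D'\tau\leq0.4\,\Theta$.

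By Lemmas \ref{l:marking} and \ref{l:norm} and by \eqref{e:noise}, we have $\E_0\nr X\leq4\Theta r/L$. Hence $\nr X\leq\tau$ with $\PP_0$-probability at least $0.99$. The same results show that $\nr X\geq0.5\,\Theta>D'\tau$ with $\PP_1$-probability at least $0.99$.

Let $a$ be uniform in $\{0,\dots,Q-1\}^\Omega$, and let $a'$ be $a+X$ reduced modulo $Q$. Under both laws $\E\nr X\leq4\Theta$, so \eqref{e:l1} gives
$$
\PP_i(a'-a\neq X)\leq\frac{\E_i|X|_1}Q\leq0.01.
$$
When $a'-a=X$, the measures $a$ and $a'$ have the same total mass. A protocol run on $(a,a')$ therefore outputs $1$ with probability at most $0.35$ under $\PP_0$, and at least $0.65$ under $\PP_1$. For some realization of its random pair $(M,F)$, we then have $P_1-P_0\geq0.3$. Proposition \ref{p:indist} yields $1+m^2s\geq10^{-4}m^{k/2}$, which is the desired bound.
\end{proof}

\subsection{Proof of Theorem \ref{t:Wp}}
We apply Proposition \ref{p:integer} with $D'=2D^p$, so that $\gamma'\geq\gamma/2$. We identify $\Omega$ with a subset of $[n]^2$ by the map $x\mapsto Nx+(1,1)$, which multiplies distances by $N$. Let $\mu_*$ be the uniform probability measure on $[n]^2$, let $\alpha=1/(4Qn^4)$, and set
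$$
\mu_a=\mu_*+\alpha\big(a-|a|_1\,\delta_{(1,1)}\big).
$$
Since $\alpha|a|_1\leq1/(4n^2)$, this is a probability measure whose masses lie between $3/(4n^2)$ and $5/(4n^2)$. If $a$ and $a'$ have the same total mass, then $\mu_a-\mu_{a'}=\alpha(a-a')$, and we claim that
\begin{equation}\label{e:relay}
\alpha N\nr{a-a'}\leq W_p^p(\mu_a,\mu_{a'})\leq\sqrt2\,\alpha N\nr{a-a'}.
\end{equation}
The first inequality holds because $|x-x'|^p\geq|x-x'|$ for lattice points. For the second, take a $W_1$-optimal plan from the positive part of $\mu_a-\mu_{a'}$ to its negative part, and route it along shortest lattice paths. This multiplies its cost by at most $\sqrt2$. The total mass of the paths is at most $1/(4n^2)$, so the mass that leaves any given site is less than the mass of $\mu_a$ at this site. We may therefore perform all the unit steps simultaneously, and leave the remaining mass in place. This defines a coupling of $\mu_a$ and $\mu_{a'}$ in which every displacement has length $0$ or $1$, and proves \eqref{e:relay}.

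By \eqref{e:relay}, a protocol for $W_p$ with factor $D$ and threshold $(\sqrt2\alpha N\tau)^{1/p}$ solves the problem of Proposition \ref{p:integer}. \qed

\subsection{Proof of Theorem \ref{t:emd}}
We apply Proposition \ref{p:integer} with $D'=3D$, so that $\gamma'\geq\gamma/3$. We encode $a\in\{0,\dots,Q-1\}^\Omega$ by the set
$$
A_a=\big\{4QNx+(i,1)\ \big|\ x\in\Omega,\ 1\leq i\leq a(x)\big\}\subset[n]^2.
$$
If $a$ and $a'$ have the same total mass, then $|A_a|=|A_{a'}|$. By the theorems of Birkhoff and Kantorovich--Rubinstein, $\EMD(A_a,A_{a'})=\Vert\mathbf 1_{A_a}-\mathbf 1_{A_{a'}}\Vert$. The measure $\mathbf 1_{A_a}-\mathbf 1_{A_{a'}}$ is obtained from the image of $a-a'$ under $x\mapsto4QNx+(0,1)$ by moving $|a-a'|_1$ signed unit masses, each over a distance at most $Q$. Together with \eqref{e:l1}, this gives
$$
2QN\nr{a-a'}\leq\EMD(A_a,A_{a'})\leq6QN\nr{a-a'}.
$$
A protocol for the earth mover distance with factor $D$ and threshold $6QN\tau$ thus solves the problem of Proposition \ref{p:integer}. \qed

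\subsection{Proof of Corollary \ref{c:hilbert}}
Fix $\tau>0$. For each $j$, a sketch of constant size distinguishes $\nr{\Phi_j(\mu)-\Phi_j(\nu)}\leq D\tau$ from $\nr{\Phi_j(\mu)-\Phi_j(\nu)}>2D\tau$ with probability $2/3$ \cite{KOR}. Taking the majority of $C\log(2J)$ independent copies lowers the error probability to $1/(3J)$. Together, these $J$ tests distinguish $\delta\leq D\tau$ from $\delta>2D\tau$, and hence $W_p\leq\tau$ from $W_p>2D\tau$. Therefore
$$
s_{2D}\big(\Prob([n]^2),W_p\big)\leq CJ\log(2J),
$$
and the result follows from Theorem \ref{t:Wp}, after adjusting $c$ and $\gamma_0$. \qed

\end{document}
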